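\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\n}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Super stable minimal submanifolds]{Bernstein theorems for super stable minimal submanifolds of higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete super stable minimal submanifold of Euclidean space of dimension at most five is affine, in every codimension and without any condition on its Gauss image or volume growth. In codimension two we remove the factor $3/2$ from Simons' inequality, up to a divergence. This gives the sharp eigenvalue bound $\lambda_1(-\Delta-|B|^2)\le-n$ for closed minimal $M^n\subset S^{n+2}$, $n\ge3$, that are not totally geodesic. It also gives the Schoen--Simon--Yau theorem in codimension two up to the optimal dimension six.
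\end{abstract}

\maketitle

\section{Introduction}

An entire minimal graph in $\R^{n+1}$ is a hyperplane when $n\le7$ \cite{si}, and need not be one when $n\ge8$ \cite{bdg}. Such a graph is stable. Schoen--Simon--Yau \cite{ssy} combined stability with Simons' formula to estimate the curvature of minimal hypersurfaces with Euclidean volume growth for $n\le5$, and Bellettini \cite{be} reached $n=6$. It is now known that no volume hypothesis is needed. This was proved in \cite{dcp,fcs} for $n=2$, by Chodosh--Li \cite{cl} for $n=3$, by Chodosh--Li--Minter--Stryker \cite{clms} for $n=4$, by Mazet \cite{ma} for $n=5$, and by Hong--Li--Wang \cite{hlw2} for $n=6$.

In higher codimension stability implies no such theorem, since complex submanifolds minimize area. Bounded slope does not suffice either, by the example of Lawson--Osserman \cite{lo}. Bernstein type results have therefore been obtained by restricting the Gauss image \cite{hjw,jxy}, or by assuming in addition that the normal bundle is flat \cite{swx}.

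Let $M^n$ be a minimal submanifold of $\R^{n+m}$ with second fundamental form $B$. We call $M$ \emph{$\delta$-super stable} if
\begin{equation}\label{st}
\delta\int_M|B|^2\phi^2\le\int_M|\n\phi|^2
\end{equation}
for all Lipschitz functions $\phi$ with compact support. For $\delta=1$ this is the \emph{super stability} of Q.~Wang \cite{wa}, which for two-sided hypersurfaces is ordinary stability. Wang proved that a complete super stable submanifold of dimension $n\ge3$ has one end, and is affine if $\int|B|^n<\infty$.

Xin--Yang \cite{xy} showed that (\ref{st}) holds with $\delta=2$ when the Gauss image lies in an open geodesic ball of radius $\frac{\sqrt2}4\pi$. They used this to carry the estimates of \cite{ssy} to every codimension, and obtained flatness for $n\le6$. Their argument needs the Gauss map twice: to bound the volume, and to make $\delta$ large enough to absorb the factor $\frac32$ in Simons' inequality.

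In this paper we ask what follows from (\ref{st}) alone. All submanifolds are smooth, connected and immersed.

\begin{thm}\label{A}
Let $M^n$ be a complete super stable minimal submanifold of $\R^{n+m}$, where $n\le5$ and $m$ is arbitrary. Then $M$ is an affine subspace.
\end{thm}

To go beyond dimension five we have to improve the factor $\frac32$. It cannot be improved as an algebraic inequality, because equality holds for complex curves and their products with Euclidean spaces. We show that in codimension two the excess is dominated by a divergence (Proposition \ref{key}). On the sphere this has the following consequence.

\begin{thm}\label{B}
Let $M^n$, $n\ge3$, be a closed minimal submanifold of the unit sphere $S^{n+2}$ that is not totally geodesic. Then the first eigenvalue of $-\Delta-|B|^2$ satisfies
$$\lambda_1(-\Delta-|B|^2)\le-n .$$
Equality holds if and only if $M$ covers a minimal Clifford hypersurface of a totally geodesic $S^{n+1}$.
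\end{thm}

For hypersurfaces this is the estimate of Simons \cite{si}, with the equality case of \cite{wu,pe}. It is false for $n=2$, since the Veronese surface has $|B|^2=\frac43$. In higher codimension, the inequality of \cite{ll,cx} leads at best to $-\frac23n$, and Lu \cite{lu} obtains the constant $n$ only for a larger potential. The lower bound $\frac23n$ for $\max|B|^2$ was recently improved in \cite{lz,le}, and Ge--Jia--Li \cite{gjl} have proved the sharp bound $\max|B|^2\ge n$ for $n\ge3$ in every codimension. Theorem \ref{B} contains the codimension two case of their bound. A bound on the maximum does not control the eigenvalue, and it is the eigenvalue that decides whether a cone is super stable.

We say that $M$ has \emph{Euclidean volume growth} if the geodesic balls $\mc B_\rho$ about some point satisfy $\Vol(\mc B_\rho)\le C\rho^n$.

\begin{thm}\label{C}
Let $M^n\subset\R^{n+m}$, $n\ge3$, be a complete $\delta$-super stable minimal submanifold with Euclidean volume growth, where $\delta\ge1$. Suppose that
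\begin{equation}\label{hyp}
\text{\rm(i) }\ \delta>\frac{3(n-2)^2}{8(n-1)},\qquad\text{or}\qquad
\text{\rm(ii) }\ m=2\ \text{ and }\ \delta>\frac{(n-2)^2}{4(n-1)}.
\end{equation}
Then $M$ is an affine subspace.
\end{thm}

For $\delta=1$, case (ii) covers $n\le6$. This is optimal, because there are nonflat smooth area-minimizing hypersurfaces in $\R^8$. In general, the number in (ii) is the largest $\delta$ for which the cones over Clifford hypersurfaces satisfy (\ref{st}); see \cite{hlw1} for the hypersurface theory. For the value $\delta=2$ of \cite{xy}, Theorem \ref{C} covers $n\le8$ in every codimension and $n\le10$ in codimension two.

The new ingredient is the differential inequality of \S3, which rests on a Kato-type inequality proved in \S2. In \S4 we prove a curvature estimate, and in \S6 we combine it with dimension reduction, following the scheme of \cite{be,hlw1}. The volume estimate of \S5 is that of \cite{clms,ma}; we check that it does not depend on the codimension.

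The results fall short of a complete theory in two respects. In dimension six we need a volume hypothesis, and for $\delta=1$ we reach that dimension only when $m\le2$. We also make no progress on the question of \cite{lo} about the optimal slope bound for entire graphs.

\section{Kato-type inequalities}

Let $M^n$ be a minimal submanifold of codimension $m$ in Euclidean space ($c=0$) or in the unit sphere ($c=1$). Let $\{e_i\}$ and $\{\nu_\alpha\}$ be local orthonormal tangent and normal frames, and let $A_\alpha$ be the shape operators. We write $\n_jA_\alpha$ for the $\nu_\alpha$-component of $\n_{e_j}B$. By the Codazzi equations and minimality, $(\n_jA_\alpha)_{pq}$ is totally symmetric and trace-free in $j,p,q$. Norms of tensors are Hilbert--Schmidt norms, $\|\cdot\|$ is the operator norm, and repeated Latin indices are summed.

Simons' formula \cite{si,cdk} is
\begin{equation}\label{simons}
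\tfrac12\Delta|B|^2=|\n B|^2+nc|B|^2-\sum_{\alpha,\beta}\langle A_\alpha,A_\beta\rangle^2-\sum_{\alpha,\beta}|[A_\alpha,A_\beta]|^2 .
\end{equation}
The two sums together are at most $\frac32|B|^4$ \cite{ll,cx}. We also use the inequality $|[A_1,A_2]|^2\le2|A_1|^2|A_2|^2$ of \cite{cdk}.

\begin{lem}\label{basic}
Let $n\ge2$, $s>0$, $s\ge1-\frac2n$ and $\tau>0$. Then $v_\tau=(|B|^2+\tau)^{s/2}$ satisfies
\begin{equation}\label{vt}
\Delta v_\tau\ge-\tfrac32s|B|^2v_\tau+snc\,|B|^2(|B|^2+\tau)^{s/2-1}.
\end{equation}
\end{lem}

\begin{proof}
By the algebraic inequality behind the Kato inequality of \cite{ssy}, the vector with components $\langle A_\alpha,\n_jA_\alpha\rangle$ has length at most $\sqrt{n/(n+2)}\,|A_\alpha||\n A_\alpha|$ for each $\alpha$. Summing over $\alpha$ and using the Cauchy--Schwarz inequality gives $|\n B|^2\ge(1+\frac2n)|\n|B||^2$. For $h=(|B|^2+\tau)^{1/2}$ we have $|\n h|\le|\n|B||$, so (\ref{simons}) yields
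$$h\Delta h\ge\tfrac2n|\n h|^2+nc|B|^2-\tfrac32|B|^4 .$$
Now compute $\Delta h^s$.
\end{proof}

In codimension two the shape operators form one complex matrix. We need a Kato-type inequality for this matrix that takes the normal curvature into account.

\begin{lem}\label{kato}
Let $n\ge3$. Let $A=A_1+\ii A_2$ be a complex symmetric trace-free $n\times n$ matrix with $|A|=1$, and put $H=2\ii[A_1,A_2]$. Let $Y_{jpq}$ be a complex totally symmetric trace-free tensor, and put $\zeta_j=\bar A_{pq}Y_{jpq}$. Then $H$ is Hermitian, $\|H\|\le1$, and
\begin{equation}\label{k1}
|Y|^2-|\zeta|^2\ge2\,\zeta^*(1+H)(n-2H)^{-1}\zeta .
\end{equation}
\end{lem}

\begin{proof}
The matrix $[A_1,A_2]$ is real and skew, so $\|[A_1,A_2]\|^2\le\frac12|[A_1,A_2]|^2\le\frac14$. This proves the assertions about $H$.

We claim that for every $z\in\mathbb C^n$,
\begin{equation}\label{k2}
(n-1)|Az|^2+|A\bar z|^2\le(n-1)|z|^2 .
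\end{equation}
After multiplying $z$ by a scalar and applying a real rotation, we may assume $z=\cos\varphi\,e_1+\ii\sin\varphi\,e_2$. Write
$$A=\begin{pmatrix}P&Q^T\\ Q&*\end{pmatrix},\qquad P=\begin{pmatrix}p+a&b\\ b&p-a\end{pmatrix}.$$
Since $\tr A=0$,
$$1\ge2|a|^2+2|b|^2+2|Q|^2+\tfrac{2n}{n-2}|p|^2 .$$
Moreover
$$|Pz|^2=|p|^2+|a|^2+|b|^2+2\cos2\varphi\,\mathrm{Re}(\bar pa)-2\sin2\varphi\,\im(\bar ab),$$
and the last term changes sign when $z$ is replaced by $\bar z$. Hence the right side of (\ref{k2}) minus the left side is at least
$$(n-2)\Big[\Big(\tfrac n{n-2}|p|-|a\cos2\varphi|\Big)^2+\big(|a\sin2\varphi|-|b|\big)^2+|Q|^2\Big]\ge0 .$$

Let $V$ be the orthogonal projection of $z\otimes A$ to the totally symmetric trace-free tensors. The symmetrization of $z\otimes A$ has squared norm $\frac13(|z|^2+2|A\bar z|^2)$ and trace $\frac23Az$. Therefore
$$|V|^2=\tfrac13\Big(|z|^2+2|A\bar z|^2-\tfrac4{n+2}|Az|^2\Big).$$
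We have $|Az|^2-|A\bar z|^2=z^*Hz$. So (\ref{k2}), applied to $\bar z$, reads $n|A\bar z|^2+z^*Hz\le(n-1)|z|^2$. It follows that
$$|V|^2\le\frac{z^*(n-2H)z}{n+2}.$$
Since $z^*\zeta$ is the Hermitian product of $Y$ and $V$, we have $|z^*\zeta|\le|Y||V|$. Taking $z=(n-2H)^{-1}\zeta$ gives $|Y|^2\ge(n+2)\zeta^*(n-2H)^{-1}\zeta$, which is (\ref{k1}).
\end{proof}

\section{Auxiliary vector fields via the normal curvature}

Throughout this section $m=2$ and $n\ge3$. Put
$$u=|B|,\qquad A=A_1+\ii A_2,\qquad C=[A_1,A_2],\qquad D=|A_1|^2|A_2|^2-\langle A_1,A_2\rangle^2 .$$
Then (\ref{simons}) becomes
\begin{equation}\label{s2}
\dv(u\n u)=|\n B|^2+ncu^2-u^4+2D-2|C|^2 .
\end{equation}
The term $2D-2|C|^2$ can be as negative as $-\frac12u^4$. Our aim is to remove it.

\begin{pro}\label{key}
There are positive constants $\ep,L$, depending only on $n$, and a locally Lipschitz vector field $X$ on $M$, such that $|X|\le L|B||\n B|$ and
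\begin{equation}\label{main}
\dv X\ge\big|\n|B|\big|^2+nc|B|^2-|B|^4+\ep\big(|\n B|^2+D\big)
\end{equation}
almost everywhere.
\end{pro}

We first work on the set where $u>0$. Define $K=C/u^2$ and $F=C/u$, so that $|K|^2\le\frac12$ and $\|K\|\le\frac12$. Decompose
\begin{equation}\label{dec}
\n_jA=\frac{\xi_j+\ii\eta_j}{u}\,A+Z_j,\qquad \tr(\bar AZ_j)=0,
\end{equation}
with $\xi_j,\eta_j$ real. Then $\xi=\n u$ and
$$|\n B|^2=|\xi|^2+|\eta|^2+|Z|^2 .$$
Let $w_j=u\eta_j=\im\tr(\bar A\n_jA)$. We introduce the vector fields
$$X'_i=K_{ij}w_j,\qquad X''_i=F_{il}\n_jF_{jl}-F_{jl}\n_jF_{il}.$$
A rotation of the normal frame multiplies $A$ by a unit scalar. A reflection conjugates $A$ and changes the signs of $C$ and $w$. Hence $X'$ and $X''$ do not depend on the frame.

\begin{lem}\label{div}
We have
\begin{align}
\dv X'&=\mc G+2c\frac{|C|^2}{u^2}-\frac12|C|^2+\frac2{u^2}\sum_\alpha\langle C,A_\alpha CA_\alpha\rangle,\label{d1}\\
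\dv X''&=\mc N-(n-2)c\frac{|C|^2}{u^2}+\frac1{2u^2}\sum_\alpha|A_\alpha C+CA_\alpha|^2,\label{d2}
\end{align}
where $\mc G$ and $\mc N$ satisfy
\begin{align}
\mc G&\le|\eta|^2+\tfrac12|Z|^2,\label{g}\\
\mc N&\le\tfrac{n-2}{n-1}|\eta+K\xi|^2+\tfrac13\big(|K|^2|\xi|^2-2|K\xi|^2\big).\label{nn}
\end{align}
\end{lem}

\begin{proof}
Let $E_{ij}=e_ie_j^T-e_je_i^T$. The Gauss and Ricci equations give
$$R_{ij}=cE_{ij}+\sum_\alpha A_\alpha E_{ij}A_\alpha,\qquad [\n_i,\n_j]A=[R_{ij},A]-\ii C_{ij}A .$$
The Codazzi equations and minimality give
$$\n_iC_{ij}=w_j .$$
The $2$-form $C$ is closed, being the curvature of the normal bundle up to sign.

Since $[A,\bar A]=-2\ii C$, we obtain
$$\n_iw_j-\n_jw_i=2\im\tr\big(\overline{\n_iA}\,\n_jA\big)+(4c-u^2)C_{ij}+4\sum_\alpha(A_\alpha CA_\alpha)_{ij}.$$
This gives (\ref{d1}) with
$$\mc G=|\eta|^2+K_{ij}\im\tr\big(\overline{\n_iA}\,\n_jA\big)-2K_{ij}\xi_i\eta_j ,$$
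where the last term comes from differentiating $u^{-2}$. By (\ref{dec}),
$$\im\tr\big(\overline{\n_iA}\,\n_jA\big)=\xi_i\eta_j-\eta_i\xi_j+\im\tr(\bar Z_iZ_j).$$
The terms containing $\xi$ cancel. Thus $\mc G=|\eta|^2+K_{ij}\im\tr(\bar Z_iZ_j)$, and (\ref{g}) follows from $\|K\|\le\frac12$.

Next put $\Theta_{ijl}=\n_iF_{jl}$ and $\theta_l=\Theta_{jjl}$. Then
$$\dv X''=|\theta|^2-\Theta_{ijl}\Theta_{jil}+F_{il}[R_{ij},F]_{jl},$$
and the formula for $R_{ij}$ gives
$$[R_{ij},F]_{jl}=\Big((2-n)cF+\sum_\alpha(A_\alpha^2F+A_\alpha FA_\alpha)\Big)_{il}.$$
This is (\ref{d2}) with $\mc N=|\theta|^2-\Theta_{ijl}\Theta_{jil}$.

Split $\Theta=\Theta^a+\Theta^0$, where $\Theta^a$ is alternating and $\Theta^0$ has vanishing cyclic sum. Then
$$\Theta_{ijl}\Theta_{jil}=\tfrac12|\Theta^0|^2-|\Theta^a|^2 .$$
Projecting $\Theta^0$ to its trace part shows that $|\Theta^0|^2\ge\frac2{n-1}|\theta|^2$. Hence $\mc N\le\frac{n-2}{n-1}|\theta|^2+|\Theta^a|^2$. From $\n_iC_{ij}=w_j$ we get $\theta=\eta+K\xi$. Since $C$ is closed,
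$$\Theta^a_{ijl}=-\tfrac13(\xi_iK_{jl}+\xi_jK_{li}+\xi_lK_{ij}).$$
Its squared norm is $\frac13(|K|^2|\xi|^2-2|K\xi|^2)$, which proves (\ref{nn}).
\end{proof}

Now set
$$X=u\n u-\kappa X'-\frac{2\kappa}{n-2}X'',\qquad\kappa=\frac7{10}.$$
The ratio of the two coefficients is chosen so that the terms $c|C|^2/u^2$ cancel. By (\ref{s2}) and Lemma \ref{div},
\begin{equation}\label{sum}
\dv X=|\n u|^2+ncu^2-u^4+\mc Q+\mc R,
\end{equation}
where
\begin{align*}
\mc Q&=2D-2|C|^2+\frac\kappa2|C|^2-\frac\kappa{u^2}\sum_\alpha\Big(2\langle C,A_\alpha CA_\alpha\rangle+\frac{|A_\alpha C+CA_\alpha|^2}{n-2}\Big),\\
\mc R&=|\eta|^2+|Z|^2-\kappa\mc G-\frac{2\kappa}{n-2}\mc N .
\end{align*}

\begin{lem}\label{Q}
$\mc Q\ge\frac1{40}D$.
\end{lem}

\begin{proof}
Rotate the normal frame so that $\langle A_1,A_2\rangle=0$. If $D=0$, then $C=0$ and $\mc Q=0$. Otherwise put $t=|C|^2/D$, and diagonalize $A_1$, with eigenvalues $a_i$. Then $C_{ij}=(a_i-a_j)(A_2)_{ij}$. For $i\ne j$, the condition $\tr A_1=0$ gives $|A_1|^2\ge a_i^2+a_j^2+\frac{(a_i+a_j)^2}{n-2}$. Hence the term $\alpha=1$ of the sum in $\mc Q$ satisfies
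\begin{align*}
\sum_{i,j}\Big(2a_ia_j+\frac{(a_i+a_j)^2}{n-2}\Big)C_{ij}^2&\le\sum_{i,j}\big(|A_1|^2-(a_i-a_j)^2\big)C_{ij}^2\\
&\le|A_1|^2|C|^2-\frac{|C|^4}{|A_2|^2}=(1-t)|A_1|^2|C|^2 ,
\end{align*}
by the Cauchy--Schwarz inequality. The term $\alpha=2$ is estimated in the same way. Therefore
$$\mc Q\ge D\Big(\kappa t^2-\big(2+\tfrac\kappa2\big)t+2\Big).$$
The minimum of this polynomial is $2-\frac{2.35^2}{2.8}>\frac1{40}$.
\end{proof}

\begin{lem}\label{R}
$\mc R\ge\ep(n)|\n B|^2$ for some $\ep(n)>0$.
\end{lem}

\begin{proof}
By (\ref{g}) and (\ref{nn}),
\begin{equation}\label{r1}
\mc R\ge\frac3{10}|\eta|^2+\frac{13}{20}|Z|^2-\frac{7|\eta+K\xi|^2}{5(n-1)}-\frac{7\big(|K|^2|\xi|^2-2|K\xi|^2\big)}{15(n-2)} .
\end{equation}
In particular $\mc R\ge\frac{13}{20}|Z|^2-|\xi|^2-2|\eta|^2$. So it suffices to bound $\mc R$ below by a positive multiple of $|\xi|^2+|\eta|^2$.

Apply Lemma \ref{kato} to $A/u$ and $Y=\n A$. Here $H=2\ii K$, $\zeta=\xi+\ii\eta$, $|Y|^2-|\zeta|^2=|Z|^2$, and
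$$\zeta^*H\zeta=4\langle\eta,K\xi\rangle,\qquad\zeta^*H^2\zeta=4|K\xi|^2+4|K\eta|^2 .$$

\emph{The case $n\ge4$.} Put $d=\eta+2K\xi$ and $b=|\xi|^2-4|K\xi|^2\ge0$. Using $(n-2H)^{-1}\ge\frac1{n+2}$ in (\ref{k1}), we get $|Z|^2\ge\frac2{n+2}(|d|^2+b)$. Also $\eta+K\xi=\frac12(\eta+d)$ and $|K|^2|\xi|^2-2|K\xi|^2\le\frac12b$. So
$$\mc R\ge\frac3{10}|\eta|^2+\frac{13|d|^2}{10(n+2)}-\frac{7|\eta+d|^2}{20(n-1)}+\Big(\frac{13}{10(n+2)}-\frac7{30(n-2)}\Big)b .$$
The coefficient of $b$ is positive. By the Cauchy--Schwarz inequality, the negative term is at most $\frac{7(3n+19)}{78(n-1)}\le\frac{217}{234}$ times the sum of the first two terms. Thus $\mc R$ controls $|\eta|^2$, $|d|^2$ and $b$, and hence also $|\xi|^2=b+|d-\eta|^2$.

\emph{The case $n=3$.} Using $(3-2H)^{-1}\ge\frac19(3+2H)$ in (\ref{k1}), we get
$$|Z|^2\ge\tfrac29\big(3|\xi|^2+3|\eta|^2+20\langle\eta,K\xi\rangle+8|K\xi|^2+8|K\eta|^2\big).$$
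Write $\xi=\xi'+\xi''$ with $\xi''\in\ker K$ and $\xi'\perp\ker K$. As $K$ has rank at most two,
$$|K|^2|\xi|^2-2|K\xi|^2=|K|^2|\xi''|^2\le\tfrac12|\xi''|^2 .$$
Substituting in (\ref{r1}) gives
$$\mc R\ge\tfrac1{30}|\eta|^2+\tfrac{52}{45}|K\eta|^2+\tfrac{67}{45}\langle\eta,K\xi\rangle+\tfrac{13}{30}|\xi'|^2+\tfrac15|\xi''|^2+\tfrac{41}{90}|K\xi|^2 .$$
We have $|\eta|^2\ge4|K\eta|^2$ and $|\langle\eta,K\xi\rangle|\le|K\eta||\xi'|$. Hence
$$\mc R\ge\tfrac1{900}|\eta|^2+\tfrac15|\xi''|^2+\Big(\tfrac{289}{225}|K\eta|^2-\tfrac{67}{45}|K\eta||\xi'|+\tfrac{13}{30}|\xi'|^2\Big).$$
The form in parentheses is positive definite, because $4\cdot\frac{289}{225}\cdot\frac{13}{30}>2.22>(\frac{67}{45})^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Where $B\ne0$, inequality (\ref{main}) follows from (\ref{sum}) and Lemmas \ref{Q} and \ref{R}. The field $X$ has the form $\Phi(B)\n B$, where $\Phi$ is positively homogeneous of degree one and smooth away from the origin. So $\Phi$ is Lipschitz, and $X$, extended by zero, is locally Lipschitz and satisfies the stated bound. Both sides of (\ref{main}) vanish almost everywhere on $\{B=0\}$.
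\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Integrating (\ref{main}) gives
\begin{equation}\label{int}
\int_M\Big(|B|^4-\big|\n|B|\big|^2\Big)\ge n\int_M|B|^2+\ep\int_M\big(|\n B|^2+D\big).
\end{equation}
The test function $|B|$ therefore shows that $\lambda_1\le-n$.

If equality holds, then $\n B=0$ and $D=0$. So $B$ takes values in a parallel normal line field, and $M$ lies in a totally geodesic $S^{n+1}$. By (\ref{s2}), $|B|^2=n$, and $M$ covers a Clifford hypersurface by \cite{cdk,la}. Conversely, such submanifolds have $|B|^2=n$, so $\lambda_1=-n$.
\end{proof}

\section{Curvature estimates of Schoen--Simon--Yau type}

In this section $M^n\subset\R^{n+m}$, $n\ge3$, is minimal and $\delta$-super stable, where $\delta\ge1$ satisfies (\ref{hyp}). We set
$$v=|B|^s,\qquad s=\frac{n-2}n\ \text{ in case (i)},\qquad s=1\ \text{ in case (ii)}.$$
From now on $C$ denotes a constant. In case (i) we have
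\begin{equation}\label{sd}
\delta>\frac{3(n-2)}{2n}.
\end{equation}
For $n\le5$ this follows from $\delta\ge1$, and for $n\ge6$ from (\ref{hyp}).

\begin{lem}\label{cac}
The function $v$ lies in $W^{1,2}_{loc}$, and $\Delta v\ge-\frac32|B|^2v$ weakly. For every Lipschitz $\phi$ with compact support,
\begin{equation}\label{cc}
\int_M|\n(v\phi)|^2+\int_M|B|^2v^2\phi^2\le C(n,\delta)\int_Mv^2|\n\phi|^2 .
\end{equation}
\end{lem}

\begin{proof}
By (\ref{st}) it suffices to estimate the first integral. In case (i), (\ref{vt}) and (\ref{st}) give
\begin{align*}
\int|\n(v_\tau\phi)|^2&=-\int\phi^2v_\tau\Delta v_\tau+\int v_\tau^2|\n\phi|^2\\
&\le\frac{3s}{2\delta}\int|\n(v_\tau\phi)|^2+\int v_\tau^2|\n\phi|^2 .
\end{align*}
Use (\ref{sd}) and let $\tau\to0$.

In case (ii), multiply (\ref{main}) by $\phi^2$, integrate, and apply (\ref{st}) to $v\phi$. We obtain
\begin{align*}
\int\big(|\n v|^2+\ep|\n B|^2\big)\phi^2&\le\int v^4\phi^2+2L\int v|\n B||\phi||\n\phi|\\
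&\le\int|\n v|^2\phi^2+C\int v|\n B||\phi||\n\phi|+\int v^2|\n\phi|^2 .
\end{align*}
Young's inequality bounds $\int|\n B|^2\phi^2$ by $C\int v^2|\n\phi|^2$, and (\ref{cc}) follows.

In both cases the differential inequality is the limit of (\ref{vt}) as $\tau\to0$.
\end{proof}

Let $B_r(y)$ be a ball in $\R^{n+m}$, and let $D_r(y)$ be its preimage in $M$. Suppose that $M$ is properly immersed and
\begin{equation}\label{vol}
\Vol(D_r(y))\le\Lambda r^n\qquad\text{for all }y\in\R^{n+m},\ r>0 .
\end{equation}
Define the scale invariant quantity
$$E(y,r)=r^{s-n}\int_{D_r(y)}v .$$

\begin{thm}\label{eps}
There is $\ep_0=\ep_0(n,\delta,\Lambda)>0$ such that $E(y,r)\le\ep_0$ implies $|B|\le8/r$ on $D_{r/4}(y)$.
\end{thm}

\begin{proof}
Take $r=1$, write $D_\rho=D_\rho(y)$, and suppose that $E=E(y,1)\le1$. Let $\chi$ be a standard cut-off function for $D_1$, equal to $1$ on $D_{3/4}$, and let $f=\chi^{(n+2)/2}v$. The Michael--Simon inequality \cite{ms}, (\ref{cc}) and H\"older's inequality give
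$$\|f\|_{L^{2n/(n-2)}}^2\le C\int\chi^nv^2\le C\|f\|_{L^{2n/(n-2)}}^{2n/(n+2)}\,E^{4/(n+2)} .$$
Hence $\int_{D_{3/4}}v^2\le CE^2$. By (\ref{cc}), $\int_{D_{1/2}}|B|^{2+2s}\le CE^2$. By H\"older's inequality and (\ref{vol}), $\int_{D_{1/2}}|B|^2\le CE^{2/(1+s)}\le CE$. Therefore
$$\int_{D_{1/2}}|B|^2v\le CE^{3/2}.$$

The mean value inequality on minimal submanifolds (see \cite[Chapter 1]{cm}), applied to $\Delta v\ge-\frac32|B|^2v$, gives
\begin{equation}\label{mv}
\frac d{d\rho}\Big(\rho^{-n}\int_{D_\rho}v\Big)\ge-\frac34\rho^{1-n}\int_{D_\rho}|B|^2v .
\end{equation}
Integrating from $\sigma$ to $\frac12$, we get
$$E(y,\sigma)\le2^n\sigma^sE+C(\sigma)E^{3/2}.$$
Fix $\sigma$ with $2^n\sigma^s\le\frac14$. If $E$ is small enough, then $E(y,\sigma)\le\frac12E$. We may iterate this at the scales $\sigma^j$, and also start from any centre $y'\in B_{1/2}(y)$ and radius $\frac12$. Thus, for $\ep_0$ small,
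\begin{equation}\label{all}
E(y',\rho)\le C\ep_0\qquad\text{for all }y'\in B_{1/2}(y),\ \rho\le\tfrac12 .
\end{equation}

Let $x$ denote the immersion, and let $p$ maximize $(\frac12-|x-y|)|B|$ on $D_{1/2}$. Suppose that the maximum exceeds $2$, and put $\rho=1/|B|(p)$. Then $|B|\le2/\rho$ on $D_\rho(x(p))$. Applying (\ref{mv}) with centre $x(p)$ and Gronwall's inequality, we find $1=\rho^sv(p)\le CE(x(p),\rho)$. This contradicts (\ref{all}) when $\ep_0$ is small. So the maximum is at most $2$, and $|B|\le8$ on $D_{1/4}$.
\end{proof}

\section{Volume estimates}

The first lemma is a case of a theorem of Florit-Simon \cite{fs}. We include a short proof.

\begin{lem}\label{proper}
A complete minimal submanifold of $\R^{n+m}$ with Euclidean volume growth is properly immersed and satisfies (\ref{vol}) for some $\Lambda$.
\end{lem}

\begin{proof}
Assume $x(p_0)=0$, and let $d$ be the intrinsic distance from $p_0$. Since $\dv x^T=n$,
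$$\dv(d^{-n}x^T)\ge nd^{-n}\big(1-|x|/d\big)\ge0 .$$
Integrate against a function of $d$ that vanishes near $p_0$, equals $1$ for $1\le d\le R$, and decreases linearly to $0$ at $d=2R$. The volume growth then gives
$$\int_{\{d>1\}}d^{-n}\big(1-|x|/d\big)<\infty .$$
If $|x(q)|\le\frac12d(q)$, then $1-|x|/d\ge\frac27$ on the geodesic ball of radius $\frac18d(q)$ about $q$. By \cite{ms}, this ball has volume at least $d(q)^n/C$. It therefore contributes a fixed positive amount to the integral, which is impossible when $d(q)$ is large. Thus $|x|>\frac12d$ outside a compact set. Properness follows, and the monotonicity formula gives (\ref{vol}).
\end{proof}

Put $a=\frac{11}{10}$ and $\gamma=\frac{40}{43}$. For an orthonormal frame in a Riemannian $5$-manifold, let
$$\mathrm{BRic}(e_1,e_2)=\sum_{i\ge2}\sec(e_1,e_i)+\gamma\sum_{j\ge3}\sec(e_2,e_j).$$
We use the following purely intrinsic result.

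\begin{thm}[{Mazet \cite[Theorem 4.1]{ma}, Antonelli--Xu \cite{ax}}]\label{bubble}
Let $N^5$ be a complete connected noncompact Riemannian manifold. Suppose that a smooth function $W$ satisfies $W+\mathrm{BRic}\ge\frac3{10}$ and
$$\int_NW\psi^2\le a\int_N|\n\psi|^2\qquad\text{for all }\psi\in C_c^1(N).$$
Let $\Omega$ be an open set with compact smooth boundary whose closed $100\pi$-neighbourhood is not all of $N$. Then there is an open set $\Omega_*\supset\Omega$ in that neighbourhood, with compact smooth boundary, such that each component of $\partial\Omega_*$ has volume at most an absolute constant.
\end{thm}

Indeed, Mazet's theorem produces $\Omega_*$ with $\lambda_1(-\frac{43}{29}\Delta+\Ric_-)\ge\frac3{20\gamma}$ on $\partial\Omega_*$, where $\Ric_-$ is the least Ricci eigenvalue. Since $\frac{43}{29}<\frac32$, the spectral Bishop--Gromov theorem \cite[Theorem 1]{ax} bounds the volume of each component.

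\begin{pro}\label{growth}
A complete, simply connected, super stable minimal submanifold $M^5\subset\R^{5+m}$ has Euclidean volume growth.
\end{pro}

\begin{proof}
We follow \cite{clms,ma}. Let $x(p_0)=0$, $r=|x|$ and $N=M\setminus x^{-1}(0)$. The metric $\tilde g=r^{-2}g$ on $N$ is complete, because $\log r$ is $1$-Lipschitz for it. Put $\beta=|\n r|^2$ and $r_i=e_i(r)$.

Substitute $\phi=r^{-3/2}\psi$ in (\ref{st}) and use $\Delta r^2=10$. This gives the integral inequality of Theorem \ref{bubble} on $(N,\tilde g)$, with
$$W=a\big(r^2|B|^2-\tfrac{15}2+\tfrac{21}4\beta\big).$$
The sectional curvatures of the two metrics are related by
$$\widetilde{\sec}(e_i,e_j)=r^2\sec(e_i,e_j)+2-\beta-r_i^2-r_j^2+\langle x,B_{ii}+B_{jj}\rangle .$$
Summing, and using the Gauss equation, minimality and $2\gamma\le3-\gamma$, we obtain
$$\widetilde{\mathrm{BRic}}\ge8+6\gamma-(8+3\gamma)\beta-\sum_\alpha q(rA_\alpha,t_\alpha).$$
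Here $t_\alpha=-\langle x,\nu_\alpha\rangle/r$ and
$$q(A,t)=\sum_{i\ge1}A_{1i}^2+\gamma\sum_{j\ge2}A_{2j}^2+\gamma A_{11}A_{22}+t\big((3-\gamma)A_{11}+2\gamma A_{22}\big).$$

For every real symmetric trace-free $5\times5$ matrix $A$ and every real $t$,
\begin{equation}\label{alg}
q(A,t)\le a|A|^2+5t^2 ;
\end{equation}
compare \cite[Proposition 3.3]{ma}. To check this, note that the off-diagonal entries are absorbed since $2a>1>\gamma$. Also $\sum_{j\ge3}A_{jj}^2\ge\frac13(A_{11}+A_{22})^2$. What remains is a quadratic form in $A_{11},A_{22},t$. Completing the square shows that it is nonnegative even when $5$ is replaced by $4.86$.

Apply (\ref{alg}) to each normal direction. Since $\sum_\alpha t_\alpha^2=1-\beta$, we get
$$W+\widetilde{\mathrm{BRic}}\ge\big(3+6\gamma-\tfrac{15}2a\big)(1-\beta)+\big(3\gamma-\tfrac94a\big)\beta\ge\tfrac3{10}.$$
So Theorem \ref{bubble} applies to $(N,\tilde g)$ in every codimension.

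Choose a smooth connected domain $\Omega$ with $\mc B_\rho\subset\Omega\subset\mc B_{2\rho}$ and $\partial\Omega\subset N$, and let $\Omega_*$ be the set obtained from $\Omega\cap N$. Then $\Omega\cup\Omega_*$ is relatively compact in $M$, and $r\le2e^{100\pi}\rho$ on its boundary. Hence each boundary component has $g$-volume at most $C\rho^4$.

The argument of Cao--Shen--Zhu \cite{csz} shows that $M$ has one end; see \cite{wa}. Take the component of $\Omega\cup\Omega_*$ containing $\mc B_\rho$, and add to it the bounded components of its complement. The resulting domain and its complement are both connected. Since $M$ is simply connected, their common boundary is connected. The isoperimetric inequality of \cite{ms} now gives $\Vol(\mc B_\rho)\le C\rho^5$.
\end{proof}

\section{Geometric conclusions}

We first exclude cones.

\begin{lem}\label{cone}
Let $n,m$ and $\delta\ge1$ satisfy (\ref{hyp}), and let $2\le k\le n-1$. Let $\Sigma^k\subset S^{k+m}$ be a closed minimal submanifold. Suppose that the product of $\R^{n-k-1}$ with the cone over $\Sigma$, without its vertex, is $\delta$-super stable. Then $\Sigma$ is totally geodesic.
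\end{lem}

\begin{proof}
Separation of variables and the sharpness of Hardy's inequality give
\begin{equation}\label{link}
\int_\Sigma\big(\delta|B|^2\phi^2-|\n\phi|^2\big)\le\frac{(k-1)^2}4\int_\Sigma\phi^2 .
\end{equation}
Suppose that $B\not\equiv0$.

In case (i), and in case (ii) when $k=2$, the number $s=\frac23\delta$ is admissible in Lemma \ref{basic}; in case (i) this follows from (\ref{sd}). Multiply (\ref{vt}) by $v_\tau$, integrate, use (\ref{link}), and let $\tau\to0$. We get $\frac23\delta k\le\frac14(k-1)^2$. This is false for $k=2$. As $(k-1)^2/k$ is increasing, it also contradicts (i).

In case (ii) with $k\ge3$, take $\phi=|B|$. Since $\delta\ge1$, inequalities (\ref{int}) and (\ref{link}) give $\delta k\le\frac14(k-1)^2$, which contradicts (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{proper}, $M$ is proper and satisfies (\ref{vol}). We use the notation of \S4, and the standard facts about stationary varifolds in \cite{sim}. By (\ref{st}) and H\"older's inequality,
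\begin{equation}\label{l2}
\int_{D_r(y)}v^2\le Cr^{n-2s}.
\end{equation}

Let $\mc C$ be the set of pairs $(V,\mu)$ obtained from sequences $M_j$ of translates and dilates of $M$ as follows: $V$ is the varifold limit of $M_j$, and $\mu$ is the limit of the measures $|B_j|^s\,d\Vol_{M_j}$, pushed forward to $\R^{n+m}$. Every such sequence has a convergent subsequence, and $\mc C$ is closed under translations, dilations and limits. Define the closed set
$$\mc S(\mu)=\big\{y:\ \mu(\overline{B_r(y)})\ge\ep_0r^{n-s}\ \text{ for all }r>0\big\}.$$

\emph{Step 1: the structure of a limit.} By Theorem \ref{eps}, the curvatures of $M_j$ are locally uniformly bounded away from $\mc S=\mc S(\mu)$. By the compactness theorem for immersions \cite{br} and elliptic regularity, a subsequence converges smoothly to a proper minimal immersion $N\to\R^{n+m}\setminus\mc S$, where $N$ may be disconnected. Compact subsets of $N$ embed in $M_j$ for large $j$, so $N$ satisfies (\ref{st}).

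A covering argument shows that $\mc S$ has locally finite $(n-s)$-dimensional Hausdorff measure. Hence $\|V\|(\mc S)=0$ by (\ref{vol}). By (\ref{l2}), $\mu$ is absolutely continuous with respect to $\|V\|$. Thus $V$ is the varifold of $N$, and $\mu$ is the push-forward of $|B_N|^s\,d\Vol_N$.

Two smooth $n$-dimensional submanifolds have the same second fundamental form almost everywhere on their intersection. So $\mu$ is determined by $V$. In particular, $\mc S$ is invariant under all translations and dilations that preserve $V$.

\emph{Step 2: dimension reduction.} Suppose that $M$ is not affine. By Theorem \ref{eps}, $E(0,R)>\ep_0$ for all large $R$. So a tangent cone of $M$ at infinity gives a pair in $\mc C$ for which $V$ is a cone and $0\in\mc S$. Among all such pairs, choose one for which the subspace $P$ of translations preserving $V$ has the largest dimension $l$.

We have $P\subset\mc S$. If there were a point $y\in\mc S\setminus P$, a blow-up at $y$ would give another such pair, invariant along $P+\R y$. Hence $\mc S=P$.

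The position vector and the constant vectors in $P$ are tangent to $N$, and by properness their flows on $N$ are complete. Therefore $N$ is the product of $\R^l$ with the cone, without its vertex, over a closed minimal submanifold $\Sigma^k\subset S^{k+m}$, where $k=n-l-1$. Since $\mu\ne0$, some component of $\Sigma$ is not totally geodesic. In particular $k\ge2$. This contradicts Lemma \ref{cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Super stability is preserved under products with Euclidean spaces. It also passes to coverings, since it is equivalent to the existence of a positive solution of $\Delta h+|B|^2h=0$ \cite{fcs}. So we may assume that $n=5$ and that $M$ is simply connected. By Proposition \ref{growth}, $M$ has Euclidean volume growth. Condition (\ref{hyp})(i) holds because $1>\frac{27}{32}$, and Theorem \ref{C} applies.
\end{proof}

Theorem \ref{A} has a local form, in which no bound on the volume or on the Gauss image appears.

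\begin{cor}
Let $M^n\subset\R^{n+m}$, $n\le5$, be a super stable minimal submanifold, not necessarily complete. If the geodesic ball $\mc B_R(p)$ is relatively compact in $M$, then
$$|B|(p)\le\frac{C(n,m)}R .$$
\end{cor}

\begin{proof}
Otherwise there are examples with $R_j|B_j|(p_j)\to\infty$. Choose $q_j\in\mc B_{R_j}(p_j)$ maximizing $(R_j-d(p_j,\cdot))|B_j|$. Translate $q_j$ to the origin and rescale so that $|B_j|(q_j)=1$. Then $|B_j|\le2$ on geodesic balls about $q_j$ whose radii tend to infinity. A subsequence converges smoothly, in the pointed sense, to a complete super stable minimal submanifold with $|B|=1$ at the base point. This contradicts Theorem \ref{A}.
\end{proof}

\end{document}
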